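# The Ashkin–Teller domain walls and the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the domain walls of the square-lattice Ashkin–Teller model have a conformally invariant scaling limit at every point of the critical line. Their connected components converge to iterated two-valued sets of a Gaussian free field (GFF). At the decoupled point we show that these sets are an explicit function of two independent nested $\mathrm{CLE}_3$. This yields a construction of the GFF from two $\mathrm{CLE}_3$ and independent coin tosses.

The main discrete tool is an inequality bounding the effect of a change of domain on the connectivity of the random current by its effect on the covariance of the height function.

## 1 Introduction

A configuration of the Ashkin–Teller (AT) model is a pair $(\sigma,\tilde\sigma)$ of interacting Ising configurations, or equivalently a colouring of the lattice with four colours. Its *domain walls* are the dual edges separating different colours. They are the union of the interfaces of $\sigma$ and of $\tilde\sigma$, and they form branching networks.

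Alcalde López, Heeney and Lis [AHL] constructed the Ising magnetisation field from two-valued sets of the GFF, and proposed that such sets describe the whole critical AT line. Their conjecture for the random currents has since been proved in [OA1]. They also asked about the geometry of the spins, and about the resulting relation between the GFF and $\mathrm{CLE}_3$.

Convergence of the currents does not by itself settle these questions. The current is obtained from the domain walls by adding independent edges with a fixed positive density, and such an operation can change the scaling limit. For one Ising model it turns spin clusters, described by $\mathrm{CLE}_3$, into FK clusters, described by $\mathrm{CLE}_{16/3}$. We show that on the critical AT line it has no macroscopic effect.

### 1.1 Main results

A *polygon* is a finite union $\Lambda$ of faces of $\delta\mathbb Z^2$ bounded by a simple cycle. The AT measure on $\Lambda$, with $\sigma=\tilde\sigma=+1$ on $\partial\Lambda$, is
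$$
\mathbb P_\Lambda(\sigma,\tilde\sigma)\propto\prod_{uv}\exp\big(J(\sigma_u\sigma_v+\tilde\sigma_u\tilde\sigma_v)+U\sigma_u\sigma_v\tilde\sigma_u\tilde\sigma_v\big).
$$
We fix a point of the critical line $\sinh 2J=e^{-2U}$, $J\ge U$, and set
$$
g=\frac8\pi\arcsin\Big(\tfrac12\sqrt{1+e^{4U}}\Big)\in(4/3,4],\qquad \lambda=\frac\pi2,\qquad a=\lambda\sqrt g .
$$

Let $D$ be a bounded Jordan domain. Let $D_\delta$ be polygons whose boundaries converge uniformly to $\partial D$ and which eventually contain every compact subset of $D$. We write $\mathcal M_\delta$ for the collection of connected components of the domain walls in $D_\delta$, called *wall clusters*. We write $H_\delta$ for the height function, recalled in Section 2.

Let $h$ be a zero-boundary GFF in $D$, with Green's function $G_D(z,w)\sim-\log|z-w|$. Define a collection $\mathcal C(h)$ of compact sets as follows, starting in $D$ at level $b=0$.

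1. Sample the two-valued set with values $b\pm2\lambda$ [ASW]. Its loops form a $\mathrm{CLE}_4$.
2. Inside a loop with value $b+2\lambda\xi$, where $\xi=\pm1$, sample the two-valued set with values $b$ and $b+2a\xi$. This set $C$, including the loop, is a member of $\mathcal C(h)$, with sign $\xi_C=\xi$.
3. The bounded components of $\mathbb C\setminus C$ are the *holes* of $C$. Each has a *label*, either $b$ or $b+2a\xi$, and is called *odd* in the second case. Repeat the procedure in each hole, with its label as the new level.

Collections of compact sets converge if, for every $\varepsilon>0$, eventually each member of diameter greater than $\varepsilon$ of either collection is within Hausdorff distance $\varepsilon$ of a member of the other. Fields converge in $H^s_{\rm loc}(D)$, $s<-1$.

**Theorem 1.1 (Scaling limit of the domain walls).** *At every point of the critical line, as $\delta\to0$,*
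$$
(H_\delta,\mathcal M_\delta)\ \xrightarrow{(d)}\ \Big(\frac{h}{2a},\ \mathcal C(h)\Big).
$$

In particular the limit is conformally invariant. The outer boundaries of the outermost limiting networks form a $\mathrm{CLE}_4$ for every $g$. The networks themselves have the continuously varying dimension $2-1/(2g)$ [SSV].

For $U=0$ we have $g=2$, and the interfaces of $\sigma$ and $\tilde\sigma$ converge to independent nested $\mathrm{CLE}_3$ ensembles $\Gamma$ and $\tilde\Gamma$ [BH]. A *chain* is a finite sequence of loops of $\Gamma\cup\tilde\Gamma$ in which consecutive loops intersect. A *test domain* is an open polygonal Jordan domain $Q$ with rational vertices and $\overline Q\subset D$.

**Theorem 1.2 (The GFF from two $\mathrm{CLE}_3$).** *Let $U=0$. The two families of interfaces converge jointly with $(H_\delta,\mathcal M_\delta)$, and the limit has the following properties.*

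1. *For every test domain $Q$, almost surely,*
$$
\overline{Q^c\cup\bigcup\{\ell\in\Gamma\cup\tilde\Gamma:\ \ell\text{ is joined to }Q^c\text{ by a chain}\}}\;=\;Q^c\cup\bigcup\{C\in\mathcal C(h):C\not\subset Q\}. \tag{1.1}
$$
*Consequently $\mathcal C(h)$ is a measurable function of $(\Gamma,\tilde\Gamma)$.*

2. *Given $(\Gamma,\tilde\Gamma)$, the signs $\xi_C$ are independent fair coins, and*
$$
h=\pi\sqrt2\sum_{C}\xi_C\,\mathbf 1_{\{\text{odd holes of }C\}}. \tag{1.2}
$$
*The sum is ordered by generation and converges in $L^2$ against test functions.*

### 1.2 Further discussion and context

Numerical studies found AT spin interfaces of dimension $3/2$ along the whole critical line [PS]. Theorem 1.1 is consistent with this, since the holes of the limiting networks are bounded by level lines of the GFF.

At $U=0$, the appearance of $\mathrm{CLE}_4$ as the outer boundaries of the superposition of two $\mathrm{CLE}_3$ follows from the loop-soup construction of Sheffield and Werner [SW]. Theorem 1.2 identifies the whole superposition, including its holes, and the field that it carries. In the other direction, the magnetisation field determines its interfaces [PM], and by [AHL] it is a function of the GFF and coin tosses.

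We fall short of Conjecture 1.4 of [AHL], which describes the interfaces of $\sigma$ *alone* by a percolation on the two-valued sets. Our proof shows that the macroscopic interfaces of $\sigma$ and $\tilde\sigma$ lie in the members of $\mathcal C(h)$ and are together dense in them. It does not determine the route taken by an individual interface, and that conjecture remains open. Note also that Theorem 1.1 concerns compact sets. We make no claim about cluster boundaries as parametrised curves.

### 1.3 About the proof

We use two scaling limit results from recent preprints. Let $\mathcal N_\delta$ be the collection of clusters of the current in $D_\delta$, defined in Section 2.

**Theorem 1.3 ([OA1]; [DLQ1, DLQ2] for $U=0$).** *The pair $(H_\delta,\mathcal N_\delta)$ converges in law to $(h/(2a),\mathcal C(h))$. For each $\varepsilon>0$, only finitely many members of $\mathcal C(h)$ have diameter greater than $\varepsilon$.*

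**Theorem 1.4 ([ADHLM]).** *Let polygons $\Lambda_\delta$ converge in the Carathéodory sense to a bounded simply connected domain $\Lambda$. For distinct $z,w\in\Lambda$,*
$$
\mathbb E_{\Lambda_\delta}[H(z)H(w)]\longrightarrow \frac{G_\Lambda(z,w)}{4a^2}.
$$

Points are identified with nearest vertices throughout. Theorem 1.4 is proved in [ADHLM] under the hypothesis that the full-plane height correlations converge to those of the GFF. This hypothesis is established in [DKLM] for $g\ge8/3$, and in [OA1] on the whole line; see also [OA2].

Exploring wall clusters leaves regions with monochromatic boundary, in which the model starts afresh. We must show that a current cluster cannot enter such a region from its boundary. The region has no known regularity, so Theorem 1.3 does not apply to it. There are three steps.

- We bound the change in the connectivity of the current between two nested domains by the change in the height covariance. With Theorem 1.4, this transfers information from smooth domains to rough ones.
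- We deduce that a current cluster meeting the explored set stays close to it.
- We show that a second wall cluster cannot stay close to the explored set.

Comparing two ordered structures through an explicit expectation is an idea used by Lupu [Lu]. Identities between cluster signs and height correlations appear in [DLQ1, OA1]. An estimate on paths near rough boundaries is also part of the argument of [OA1]; we prove the version that we need.

**Outline.** Section 2 recalls the coupling and Section 3 contains the discrete estimates. Theorems 1.1 and 1.2 are proved in Sections 4 and 5. Appendix A collects properties of $\mathcal C(h)$.

## 2 The discrete coupling

### 2.1 Definition and main properties

Put $\tau=\sigma\tilde\sigma$. Given the colours, open each interior edge of $\Lambda$ whose endpoints have the same colour, independently with probability $1-e^{-4J}$. Open all boundary edges. Call the result $\omega$, and let $\omega^\pm$ be its part on which $\tau=\pm1$.

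The *current* $\mathbf n$ consists of the dual edges crossing closed edges. It contains the domain walls. We regard a cluster of either kind both as a set of faces and as a planar graph. Single faces count as clusters.

A current cluster $K$ divides the plane into *cells*. The *rim* of a cell is the set of corners of faces of $K$ lying in that cell. Each rim is connected in $\omega$, so it has a single colour. A cell is *odd* if the value of $\tau$ on its rim differs from that on the rim of the unbounded cell.

With independent fair signs $\xi_K$, the height function is
$$
H(z)=\sum_K\xi_K\mathbf 1\{z\text{ lies in an odd cell of }K\}.
$$
It satisfies $\tau=(-1)^H$. This is the coupling of [Lis, AHL, OA1]. In particular,
$$
\mathsf G_\Lambda(z,w):=\mathbb E_\Lambda[H(z)H(w)]=\mathbb E_\Lambda\,\#\{K:\ z\text{ and }w\text{ lie in odd cells of }K\}. \tag{2.1}
$$

The following properties are known; see [GL], [DKLM] and [AHL, Section 3.1].

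**Proposition 2.1.**

1. *Under $\mathbb P_\Lambda$, the triple $(\tau,\omega^+,-\omega^-)$ is positively associated.*
2. *Conditionally on $\tau$ on a set of vertices and on $\omega^+$ on the edges that they span, $(\tau,\omega^+)$ is positively associated.*
3. *There are $c>0$ and $L\ge2$ with the following property. Take a box of radius $Lr$ in $\Lambda$, with $r\ge\delta$, and condition on $(\tau,\omega^+)$ outside it. With probability at least $c$, the box contains an $\omega^+$ circuit surrounding the concentric box of radius $r$.*

From now on all polygons lie in a fixed bounded set. We fix a square $B$ of side $R$ containing a unit neighbourhood of this set.

### 2.2 Explorations

A *current exploration* starts from the faces outside $\Lambda$. At each step it uses the information revealed so far to select a face sharing an edge with the explored set. It then adds the current cluster of that face, revealing the colours and edge states around the added faces. A *wall exploration* does the same with wall clusters. The *sweep* is the exploration which always selects the lexicographically first unexplored face.

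Let $S$ be the explored set at a stopping time. The edge-connected components of its complement are called *chambers*.

**Lemma 2.2.** *The chambers are polygons with monochromatic boundary. Given the exploration, their interiors are independent, and a chamber $O$ has law $\mathbb P_O$ up to a flip of $\sigma$, of $\tilde\sigma$, or of both.*

*Moreover, the interiors can be coupled with a sample $\hat\omega$ of $\mathbb P_B$ so that every edge of $\hat\omega^+$ interior to a chamber is open in $\omega$.*

*Proof.* A chamber and its complement are both edge-connected, so its boundary is a simple cycle. No domain wall crosses this cycle. The revealed information involves only vertices and edges of faces of $S$, which gives the conditional law.

Flip the spins in each chamber so that its boundary is $(+,+)$. This does not change $\omega$. The resulting law is that of $\mathbb P_B$ conditioned on all edges not interior to a chamber belonging to $\omega^+$. This event is increasing, so Proposition 2.1(1) and Strassen's theorem give the coupling. ∎

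## 3 Properties of the representation

### 3.1 A correlation inequality

Call a current cluster *exposed* if no $\omega^-$ circuit surrounds it. The unbounded cell of an exposed cluster has $\tau=+1$ on its rim, so a cluster inside one of its odd cells is not exposed. Hence a vertex lies in an odd cell of at most one exposed cluster. Write $z\sim w$ if $z$ and $w$ lie in odd cells of the same exposed cluster.

**Proposition 3.1.** *Let $\Lambda'\subset\Lambda$ be polygons. There is a coupling of $\mathbb P_\Lambda$ and $\mathbb P_{\Lambda'}$, with relations $\sim$ and $\sim'$, such that for all $z,w$,*
$$
\mathbb P(z\sim w,\ z\not\sim' w)\le \mathsf G_\Lambda(z,w)-\mathsf G_{\Lambda'}(z,w). \tag{3.1}
$$

*Proof.* Extend the configuration in $\Lambda'$ by open edges and $(+,+)$ spins. As in Lemma 2.2, we can couple the two measures so that
$$
\tau\le\tau',\qquad \omega^+\subset\omega'^+,\qquad \omega^-\supset\omega'^-.
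$$

We first show that $z\sim'w$ implies $z\sim w$. Let $X$ be the union of the $\omega^-$ clusters and everything that they enclose. Let $Y$ be the union of the $\omega^+$ clusters not contained in $X$. Isolated vertices count as clusters here.

The component of $X$ containing a given vertex is surrounded by a dual circuit of $\mathbf n$ running along its outer boundary. A path through this component can be diverted along that circuit. Therefore each component of $\Lambda\setminus Y$ contains exactly one exposed cluster, together with its odd cells. It follows that
$$
z\sim w\iff z,w\in X\text{ and they lie in the same component of }\Lambda\setminus Y.
$$
The ordering gives $X'\subset X$ and $Y\subset Y'$, which proves the implication.

Next, the exposed clusters are found by the current exploration which never steps across an $\omega^-$ edge. Call its chambers *pits*. Splitting the count in (2.1) and applying Lemma 2.2 gives
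$$
\mathsf G_\Lambda(z,w)=\mathbb P(z\sim w)+\mathbb E\sum_{\text{pits }O}\mathsf G_O(z,w). \tag{3.2}
$$
Here $\mathsf G_O\ge0$, and $\mathsf G_O(z,w)=0$ unless both vertices are interior to $O$.

We now argue by induction on the number of faces of $\Lambda$, noting that (3.1) implies $\mathsf G_{\Lambda'}\le\mathsf G_\Lambda$. Since $\omega'^-\subset\omega^-$, each pit $O'$ of the primed configuration lies in a pit $O$ of the other. The pit $O$ has fewer faces than $\Lambda$, so $\mathsf G_{O'}\le\mathsf G_O$. Subtracting the two instances of (3.2) gives
$$
\mathsf G_\Lambda(z,w)-\mathsf G_{\Lambda'}(z,w)\ge\mathbb P(z\sim w)-\mathbb P(z\sim'w).
$$
By the implication above, this is (3.1). ∎

### 3.2 RSW estimates

**Lemma 3.2.** *For each $\varepsilon>0$, the numbers of current clusters and of wall clusters of diameter greater than $\varepsilon$ are tight, uniformly in $\delta$ and in the polygon.*

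*Proof.* Cover the polygon by boundedly many boxes of radius $\varepsilon/(10L)$, and fix one of them. Stop the sweep whenever it finds a cluster of diameter greater than $\varepsilon$ meeting this box. By Lemma 2.2 and Proposition 2.1(3), with conditional probability at least $c$ an $\hat\omega^+$ circuit prevents any further such cluster. Their number therefore has a geometric tail. ∎

The next estimate requires no regularity of the explored set.

**Lemma 3.3 (No long paths near the explored set).** *Fix $\varepsilon>0$, and let $S$ come from an exploration of either kind. Consider the event that some chamber contains a path of $\mathbf n$ of diameter at least $\varepsilon$ staying within distance $\eta$ of $S$. Its conditional probability tends to $0$ as $\eta\to0$, uniformly in $S$ and in $\delta\le\eta$.*

*Proof.* By Lemma 2.2, it suffices to consider dual paths $\gamma$ with these geometric properties which do not cross $\hat\omega^+$. Passing to a subpath and exchanging the axes if needed, assume that the endpoints of $\gamma$ have horizontal distance at least $\varepsilon/2$.

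**Step 1. Choosing a scale.** A *cut* is a component of the intersection of a vertical line with the interior of a chamber. We ignore lines of the lattice. Put $\eta_k=2^{-k}\eta$. A cut has class $0$ if its length exceeds $\eta_1$, and class $k\ge1$ if its length lies in $(\eta_{k+1},\eta_k]$. Only classes with $\eta_k\ge\delta$ occur.

Chambers are simply connected. Hence every vertical line between the endpoints of $\gamma$ contains a cut separating them in their chamber. For some $k$, the abscissas of lines containing such a cut of class $k$ have Lebesgue measure at least $\varepsilon/(4(k+1)^2)$.

Put
$$
s_k=10L\eta_k,\qquad N_k=\frac{\varepsilon}{8(k+1)^2s_k}.
$$
For $\theta\in[0,1)$, consider the lines with abscissas in $s_k(\theta+\mathbb Z)$. Let $E_{k,\theta}$ be the event that, for some $\gamma$, at least $N_k$ of these lines contain a class $k$ cut separating its endpoints. At most $2R/s_k$ of the lines meet $B$. Averaging over $\theta$ therefore bounds the probability in question by
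$$
\sum_k\frac{16R(k+1)^2}{\varepsilon}\ \sup_\theta\mathbb P(E_{k,\theta}). \tag{3.3}
$$

**Step 2. Counting routes.** The cuts separating two points are linearly ordered. On $E_{k,\theta}$, let $I_0$ and $I_1$ be the first and last of the class $k$ cuts in question. There are $O(\eta_k^{-4})$ choices for this pair, since each has length greater than $\eta_k/2$.

Fix a pair. On each of at least $N_k-2$ other lines, fix a class $k$ cut $I$ separating $I_0$ from $I_1$. We claim that for each $I$ there are two boxes of radius $\eta_k$, centred on $I$ and determined by the pair, of which $\gamma$ must meet at least one.

For $k\ge1$, one box containing $I$ suffices. For $k=0$, let $\alpha$ and $\beta$ be the two arcs of the chamber boundary between $I_0$ and $I_1$, and orient $I$ from $\alpha$ to $\beta$. Say that a point of $\overline I$ is *near* $\alpha$ if it is within distance $\eta$ of the chamber boundary and has a nearest boundary point on $\alpha$. Define points near $\beta$ in the same way. Every point of $I$ within distance $\eta$ of $S$ is near one of the two arcs, because $I_0$ and $I_1$ are further than $\eta$ from $I$.

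Let $x$ be the last point near $\alpha$, and let $y$ be the first point near $\beta$ at or after $x$. Join $x$ to $\alpha$ and $y$ to $\beta$ by shortest segments. Together with $[x,y]$ they separate $I_0$ from $I_1$. The open segment $(x,y)$ is further than $\eta$ from $S$, so $\gamma$ avoids it. Hence $\gamma$ passes within $\eta$ of $x$ or $y$, proving the claim.

**Step 3. Blocking.** If both boxes are surrounded by circuits as in Proposition 2.1(3), then $\gamma$ meets neither, as its diameter is much larger than $L\eta$. By Proposition 2.1(2) and (3), this has probability at least $c^2$ conditionally on what happens near the other lines. Thus
$$
\mathbb P(E_{k,\theta})\le C\eta_k^{-4}(1-c^2)^{N_k-2}.
$$
Since $N_k\ge c'\varepsilon2^{k/2}/\eta$, the sum (3.3) tends to $0$ with $\eta$. ∎

### 3.3 Confinement in rough domains

**Proposition 3.4.** *Let polygons $\Lambda_\delta$ converge to $\Lambda$ in the Carathéodory sense. One can couple $\mathbb P_{\Lambda_\delta}$ with a non-nested $\mathrm{CLE}_4$ in $\Lambda$ so that, for all distinct rational $z,w\in\Lambda$,*
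$$
\mathbb P(z\sim w\text{ and no loop surrounds both }z\text{ and }w)\longrightarrow0 .
$$

*Proof.* Let $\varphi:\mathbb D\to\Lambda$ be conformal and set $\Lambda^j=\varphi((1-1/j)\mathbb D)$. Approximate this smooth domain by polygons $\Lambda^j_\delta$. They lie in $\Lambda_\delta$ for small $\delta$. Let $\sim_j$ be the relation in $\Lambda_\delta^j$. Proposition 3.1 and Theorem 1.4 give a coupling with
$$
\limsup_{\delta\to0}\mathbb P(z\sim w,\ z\not\sim_jw)\le\frac{G_\Lambda(z,w)-G_{\Lambda^j}(z,w)}{4a^2}.
$$
The right-hand side tends to $0$ as $j\to\infty$.

Use Theorem 1.3 to couple the configuration in $\Lambda^j_\delta$ with its limit. If $z\sim_jw$, a single current cluster surrounds both points. With probability tending to $1$, it is close to a limiting cluster which also surrounds both. Indeed, a path to infinity avoiding the limit avoids the discrete cluster for small $\delta$. The two points then lie in the same loop of the first $\mathrm{CLE}_4$ in $\Lambda^j$.

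Map this $\mathrm{CLE}_4$ to $\Lambda$ by $u\mapsto\varphi(\varphi^{-1}(u)/(1-1/j))$. These maps tend locally uniformly to the identity, and a fixed point almost surely lies on no loop. The probability that the map changes whether $z$ and $w$ share a loop therefore tends to $0$. Finally, let $j=j(\delta)$ grow sufficiently slowly. ∎

## 4 Convergence of the domain walls

### 4.1 A joint subsequential limit

For either sweep, for $j\ge1$ and rational $\varepsilon>0$, stop when the $j$-th cluster of diameter greater than $\varepsilon$ has been added. This defines countably many explored sets, which we call *stopped sets*.

Pass to a subsequence and use Skorokhod's theorem. We may assume that $(H_\delta,\mathcal N_\delta)$ converges almost surely to $(h/(2a),\mathcal C(h))$, and that each stopped set $S_\delta$ converges to a closed set $S$. We also include in this convergence the countably many tight variables needed for the following statements.

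- **(L1)** For each $\varepsilon$, the numbers of clusters of either kind with diameter greater than $\varepsilon$ stay bounded. So does the number of such clusters for the current restricted to the chamber of any given rational point.
- **(L2)** No sequence of paths of $\mathbf n$ in the chambers of $S_\delta$, with diameters bounded below, stays within distance $o(1)$ of $S_\delta$.
- **(L3)** Let $\Lambda$ be a component of $\mathbb C\setminus S$, and let $\Lambda_\delta$ be the chamber of a rational point of $\Lambda$. Define $\sim$ in $\Lambda_\delta$ after flipping its boundary colour to $(+,+)$. There is a $\mathrm{CLE}_4$ in $\Lambda$ such that rational points related by $\sim$ for arbitrarily small $\delta$ lie in the same loop.

Statements (L1) and (L2) come from Lemmas 3.2 and 3.3. For (L3), note that $\Lambda_\delta\to\Lambda$ in the Carathéodory sense. To obtain the required joint law, first realise $S_\delta\to S$ almost surely. Then sample the chamber and the $\mathrm{CLE}_4$ conditionally on the exploration, using Lemma 2.2 and Proposition 3.4. We include the indicators of $z\sim w$ in the joint limit, as well as the reflected fields introduced in Lemma 4.2.

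### 4.2 Clusters and labels

**Lemma 4.1.** *Two distinct current clusters cannot converge, along any subsequence, to the same member of $\mathcal C(h)$.*

*Proof.* Stop the current sweep when the first of them is found. By (L1), along a further subsequence this is one fixed stopped set. The second cluster lies in a chamber and stays within $o(1)$ of the first. This contradicts (L2). ∎

Each $C\in\mathcal C(h)$ is therefore the limit of an eventually unique current cluster $K_\delta(C)$.

**Lemma 4.2.** *Let $w$ be a rational point in a hole $O$ of $C$ with label $\ell$. For small $\delta$, the height on the rim of the cell of $K_\delta(C)$ containing $w$ equals $\ell/(2a)$.*

*Proof.* For a test domain $Q\ni w$, explore all current clusters having a face not contained in $Q$. Let $k_\delta$ be the height on the boundary of the chamber of $w$. Reverse the signs $\xi_K$ of the clusters in this chamber, and call the new height function $H_\delta'$. Then $H'_\delta=2k_\delta-H_\delta$ in the chamber and $H'_\delta=H_\delta$ outside it.

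The pairs $(H'_\delta,\mathcal N_\delta)$ and $(H_\delta,\mathcal N_\delta)$ have the same law. We may thus assume that $H'_\delta\to h'/(2a)$, where $h'$ is a GFF with $\mathcal C(h')=\mathcal C(h)$.

Choose $Q$ with $\overline O\subset Q$ and $C\not\subset\overline Q$. An explored cluster approaching $\overline O$ has a limit meeting both $\overline O$ and $Q^c$. By (A1) this limit is $C$, so by Lemma 4.1 the cluster is $K_\delta(C)$. It follows that the chamber of $w$ eventually contains every compact subset of $O$, and that its boundary contains an edge of a face of $K_\delta(C)$. Hence $k_\delta$ is the rim height in the statement.

Since both fields converge, $k_\delta$ is eventually equal to an integer $k$, and
$$
h'=4ak-h\ \text{ in }O,\qquad h'=h\ \text{ outside }\overline Q .
$$
By (A3), holes of $C$ of both labels have boundary arcs outside $\overline Q$. By (A2), the two labels of $C$ are therefore the same for $h$ and $h'$.

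The label of $O$ for $h'$ is $4ak-\ell$, so $4ak-2\ell\in\{0,\pm2a\}$. This number is a multiple of $4a$, because $\ell\in2a\mathbb Z$. It must vanish. ∎

### 4.3 Proof of the main theorem

**Proposition 4.3.** *Let $S_\delta\to S$ be a stopped set of the wall sweep. If $K_\delta(C)$ contains a face of $S_\delta$ along a subsequence, then $C\subset S$.*

*Proof.* Write $K_\delta=K_\delta(C)$. Suppose that some $x\in C$ lies in a component $\Lambda$ of $\mathbb C\setminus S$, and let $\Lambda_\delta$ be the corresponding chamber. Along a further subsequence, $\tau$ has a fixed value on $\partial\Lambda_\delta$. We take it to be $+1$, the other case being symmetric.

Let $W$ be the set of rational points of $\Lambda$ lying in holes of $C$ whose label is an odd multiple of $2a$. By (A2) and (A3),
$$
C\cap\Lambda\subset\overline W. \tag{4.1}
$$

Take $w\in W$. By Lemma 4.2, for small $\delta$ an $\omega^-$ circuit $\gamma$ separates $w$ from $K_\delta$, and each edge of $\gamma$ borders a face of $K_\delta$. This circuit meets $\Lambda_\delta$, because both $w$ and $K_\delta$ do. It avoids $\partial\Lambda_\delta$, where $\tau=+1$. So it lies in the interior of $\Lambda_\delta$. As $K_\delta$ has a face outside $\Lambda_\delta$, the circuit surrounds $w$.

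Pick a face of $K_\delta$ along $\gamma$, and let $K(w)$ be its cluster for the current restricted to $\Lambda_\delta$. Since $K_\delta$ is connected and leaves the chamber, $K(w)$ contains a face adjacent to $\partial\Lambda_\delta$. Thus $K(w)$ is exposed in $\Lambda_\delta$, and $w$ lies in one of its odd cells. Its diameter is at least $\operatorname{dist}(w,\partial\Lambda)-o(1)$.

By (L1),the points of $W$ in any given compact subset of $\Lambda$ therefore fall into finitely many classes of the limiting relation $\sim$. By (L3), each class lies inside one loop of a $\mathrm{CLE}_4$ in $\Lambda$. Together with (4.1), this shows that $C\cap\Lambda$ is covered by a locally finite family of filled $\mathrm{CLE}_4$ loops.

These filled loops are pairwise disjoint compact subsets of $\Lambda$. The part of $C$ in the one containing $x$ is hence both open and closed in $C$. As $C$ is connected, $C\subset\Lambda$. This is impossible, since $C$ meets $S$. ∎

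*Proof of Theorem 1.1.* Fix $C\in\mathcal C(h)$, and write $K_\delta=K_\delta(C)$.

**Step 1. Uniqueness.** We claim that for each rational $\varepsilon>0$, eventually $K_\delta$ contains at most one wall cluster of diameter greater than $\varepsilon$.

Otherwise, take two such clusters along a subsequence, and stop the wall sweep when the first is found. By (L1), along a further subsequence this is one fixed stopped set $S_\delta$. Proposition 4.3 gives $C\subset S$, so all of $K_\delta$ is within $o(1)$ of $S_\delta$. The second wall cluster lies in a chamber, contradicting (L2).

**Step 2. Density.** Take a ball centred on $C$. By (A3) it contains rational points $w_1,w_2$ in holes with different labels. By Lemma 4.2, the rims of their cells have opposite values of $\tau$. They therefore differ in one of the two spins, say $\sigma$.

The edges of $K_\delta$ across which $\sigma$ changes form an even subgraph, and $w_1,w_2$ lie on opposite sides of it. Some cycle of this subgraph separates $w_1$ from $w_2$. That cycle meets the segment $[w_1,w_2]$. It also surrounds one of the two points, so its diameter is at least $\min_i\operatorname{dist}(w_i,C)-o(1)$.

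Thus every ball centred on $C$ meets a wall cluster contained in $K_\delta$ whose diameter is bounded below.

**Step 3. Conclusion.** By Step 1, the clusters found in Step 2 all eventually coincide with the wall cluster of largest diameter in $K_\delta$. This cluster therefore converges to $C$.

Conversely, consider wall clusters with diameters bounded below. Along a subsequence they lie in $K_\delta(C)$ for some $C$, and by Step 1 they converge to that $C$. Hence $\mathcal M_\delta\to\mathcal C(h)$. The initial subsequence was arbitrary, and the theorem follows. ∎

## 5 Two independent $\mathrm{CLE}_3$ and the coupling with the GFF

In this section $U=0$. A *contour* of $\sigma$ is a connected component of the dual edges across which $\sigma$ changes. Oriented with $+$ on its left, a contour has an Eulerian circuit, which is an Ising loop. By [BH], the macroscopic contours converge to the loops of $\Gamma$. The same holds for $\tilde\sigma$ and $\tilde\Gamma$.

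We also use the following consequence of the boundary estimate for double random currents in [DLQ2, Theorem 1.2].

**Proposition 5.1.** *Fix $\rho>0$. Uniformly over polygons $\Lambda\subset B$ and meshes $\delta\le r$, the probability that $\mathbf n$ joins a point at distance at least $\rho$ from $\partial\Lambda$ to a point at distance at most $r$ tends to $0$ as $r\to0$.*

The same bound holds for the contours of either spin, since they are contained in $\mathbf n$.

*Proof of Theorem 1.2.* Take a joint subsequential limit, and fix $Q$. Each loop lies in a member of $\mathcal C(h)$, and these members are disjoint. A chain therefore stays in one member. The right-hand side of (1.1) is closed by local finiteness, so it contains the left-hand side. We prove the reverse inclusion.

**Step 1. An alternating exploration.** Let $S^0_\delta$ consist of the faces not contained in $Q$. For $k\ge1$, obtain $S^k_\delta$ from $S^{k-1}_\delta$ by adding all contours that meet it. Use the contours of $\sigma$ for odd $k$ and those of $\tilde\sigma$ for even $k$, and reveal only the spin being used.

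After stage $k\ge2$, the two spins are conditionally independent. One has constant boundary conditions in each chamber of $S_\delta^{k-1}$, and the other in each chamber of $S_\delta^k$.

Include the limits $S^k$ in the joint convergence, and put $T=\overline{\bigcup_kS^k}$. By local finiteness of $\mathrm{CLE}_3$ and induction, $S^k$ is the union of $Q^c$ and some loops joined to $Q^c$ by chains. So $T$ is contained in the left-hand side of (1.1). It suffices to show that
$$
\text{a member of }\mathcal C(h)\text{ meeting a component of }\mathbb C\setminus T\text{ is contained in it.} \tag{5.1}
$$

**Step 2. Proof of (5.1).** Fix a rational point $z$ and work on the event $z\notin T$. Let $\varphi_k$ and $\varphi$ map $\mathbb D$ conformally onto the components of $z$ in $\mathbb C\setminus S^k$ and $\mathbb C\setminus T$. Normalise them to send $0$ to $z$ with positive derivative. By the kernel theorem, $\varphi_k\to\varphi$ locally uniformly.

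Fix $r_1<1$ and $\varepsilon>0$. Choose the following parameters in order, each condition holding except with probability $\varepsilon$.

- Choose $r_2\in(r_1,1)$ so that no filled loop of a $\mathrm{CLE}_4$ in $\mathbb D$ meets both $(r_1/r_2)\overline{\mathbb D}$ and $\mathbb D\setminus r_2\mathbb D$.
- Choose $\rho>0$ so that $\varphi(r_2\overline{\mathbb D})$ is further than $\rho$ from $T$.
- Choose $r>0$ so that the connection in Proposition 5.1 does not occur.
- Choose $r_3\in(r_2,1)$ so that $\varphi(r_3\partial\mathbb D)$ is within $r/2$ of $T$.

Put
$$
A=\varphi_k(r_1\overline{\mathbb D}),\qquad A'=\varphi_k(r_2\overline{\mathbb D}),\qquad D'=\varphi_k(r_3\mathbb D).
$$
For large $k$, except with probability $3\varepsilon$, the set $A'$ is further than $\rho$ from $S^k$, and $\partial D'$ is within distance less than $r$ of $S^{k-1}$. These conditions are determined at stage $k$. We condition on that stage and assume that they hold.

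Approximate $D'$ by polygons $D'_\delta$. For each spin separately, reveal the contours having a face outside $D'_\delta$. By Proposition 5.1, they all avoid $A'$ except with probability $2\varepsilon+o(1)$.

In that case each spin has constant boundary conditions in a subpolygon of $D'_\delta$ containing $A'$. Flip both boundary values to $+1$. By monotonicity of the Ising model and independence, the open $(+,+)$ edges in $A'$ stochastically dominate those under $\mathbb P_{D'_\delta}$.

Under $\mathbb P_{D'_\delta}$, Theorem 1.3 and the choice of $r_2$ show that every filled current cluster meeting $A$ lies in the interior of $A'$, except with probability $\varepsilon+o(1)$. The outer boundary of the union of these filled clusters is an open circuit surrounding $A$. No current cluster surrounds this circuit, so its colour is $(+,+)$.

By domination, the original configuration also has an open circuit in $A'$ surrounding $A$, except with total probability $6\varepsilon+o(1)$. The current cannot cross it. Hence, except with probability $6\varepsilon$, every member of $\mathcal C(h)$ meeting the interior of $A$ lies in $A'$. Letting $k\to\infty$, then $\varepsilon\to0$ and $r_1\to1$, proves (5.1) and thus (1.1).

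**Step 3. Recovering the clusters.** Let $F_Q$ denote the set in (1.1). The union of the members of $\mathcal C(h)$ is $\bigcup_Q(F_Q\cap Q)$. Two points of this union belong to the same member exactly when, for every $Q$ containing both, they are both in $F_Q$ or both outside it.

To check the nontrivial direction, let $x\in C$ and $y\in C'\ne C$. We may assume that $C'$ is not inside a hole of $C$. Choose $Q$ containing $C$ and $y$, but not all of $C'$. Then $x\notin F_Q$ and $y\in F_Q$. Hence $(\Gamma,\tilde\Gamma)$ determines $\mathcal C(h)$. By (A4), it also determines which holes are odd.

**Step 4. Recovering the field.** By Lemma 4.2, $\xi_C$ is eventually the difference between the rim heights of an odd and an even hole of $C$. This equals $\xi_{K_\delta(C)}$ times a sign determined by the colours and $\omega$. The discrete signs are independent of both. Therefore, given $(\Gamma,\tilde\Gamma)$, the $\xi_C$ are independent fair coins.

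By construction, subtracting the first $n$ generations of the sum (1.2) from $h$ leaves independent zero-boundary GFFs in the holes of generation $n$. By local finiteness, their Green's functions decrease to zero off the diagonal. They are bounded by $G_D$, so dominated convergence gives (1.2).

The joint law of $(\Gamma,\tilde\Gamma,h)$ is now determined, so convergence holds along the full sequence. ∎

## Appendix A. Properties of the two-valued sets

Properties (A1), (A2) and (A4) follow from the construction of $\mathcal C(h)$ and from [ASW, AS, SW].

**(A1)** The members of $\mathcal C(h)$ are pairwise disjoint continua in $D$, each contained in a filled loop of the first $\mathrm{CLE}_4$. Their holes are Jordan domains. A member meeting a hole of another is contained in that hole.

**(A2)** Each member has zero area. Its two labels are consecutive multiples of $2a$. In a hole, $h$ is the label plus a zero-boundary GFF. The label can therefore be read from $h$ near any boundary arc of the hole, as a limit of averages against harmonic measure.

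**(A3)** Every ball centred on a member $C$ meets holes of $C$ of both labels.

**(A4)** For $g<4$, the set $C$ determines which of its holes are odd.

*Proof of (A3).* Let $V$ be the domain enclosed by the outer boundary of $C$. Let $f$ be the function equal to the label on each hole.

In the construction of [ASW], $C$ is the closure of the union of $\partial V$ and countably many level lines. Each level line belongs to a local set $A\subset C$ whose boundary values on the two sides of the line differ by $2\lambda$.

Take averages of $h$ against harmonic measure on arcs approaching one side of such a line. They converge in probability to the boundary value on that side. The same averages of $h-f$ tend to zero, since $G_{V\setminus C}\le G_{V\setminus A}$. So $f$ cannot be almost everywhere constant in a ball meeting the line.

In the same way, averages of $f$ near an arc of $\partial V$ converge to $b+2\lambda\xi$. This lies strictly between the labels $b$ and $b+2a\xi$, because $a>\lambda$. So $f$ takes both values in every ball centred on $\partial V$ as well. ∎
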